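\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dt}{Dt}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Sym}{Sym}

\title{Free product decompositions of\\ outer automorphism groups of pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

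\begin{abstract}
Let $G$ be a non-abelian free pro-$p$ group of finite rank or a Demushkin group of rank at least $3$. We prove that $\Out(G)$ is virtually a free pro-$p$ product, one of whose factors is free of infinite rank. The same holds for the corresponding groups of surfaces with boundary. We also prove that $\Out(G)$ has infinitely many ends for every finitely generated non-trivial free pro-$p$ product $G$ other than the infinite dihedral group.
\end{abstract}

\tableofcontents

\section{Introduction}

JSJ decompositions are a main tool in the study of automorphisms of finitely generated groups (see \cite{GL}). After a group has been cut into free factors, and each factor along its JSJ tree, one is left with the automorphisms of free products and of the vertex groups. The basic examples are $\Out(F_n)$ and the mapping class groups, and these hardly ever split themselves. For $n\geq 3$ and genus at least $2$ they fix a point in every tree \cite{CV}, and $\Aut(F_n)$ has property (T) for $n\geq 6$ \cite{KKN}. Apart from a few small cases, the outer automorphism group of a free product of finite and cyclic groups is one-ended \cite{Ly}.

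Zalesskii \cite{Z} has developed JSJ theory for pro-$p$ groups, and has used it to describe $\Aut(G)$ when $G$ is an amalgam of two rigid groups. Free groups, free products and surface groups lie at the opposite extreme: the canonical trees considered in \cite{Z} are trivial for them. Their automorphism groups are virtually pro-$p$ and very large. For a free pro-$p$ group they were first studied by Lubotzky \cite{Lu}, and Roman'kov \cite{Ro} proved that they are not finitely generated. Gropper \cite{Gr} constructed Dehn twists of Demushkin groups. We know of no general structure theorem for these groups.

We show that they behave in the opposite way to their abstract counterparts. Let $F_\omega$ denote the free pro-$p$ group of countably infinite rank.

\begin{theorem}\label{main}
Let $G$ be a free pro-$p$ group of finite rank at least $2$ or a Demushkin group of rank at least $3$. Then $\Out(G)$ has an open pro-$p$ subgroup $\Gamma_0$ such that every open subgroup $\Gamma$ of $\Gamma_0$ is a free pro-$p$ product
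$$\Gamma\cong\Gamma'\amalg F_\omega .$$
\end{theorem}

The maximal pro-$p$ Galois group of a $p$-adic field is always of one of these two kinds \cite[Theorem 7.5.11]{NSW}.

\begin{corollary}
Let $G$ be the Galois group of the maximal $p$-extension of a finite extension of $\Q_p$. Then $\Out(G)$ is virtually of the form $\Gamma'\amalg F_\omega$.
\end{corollary}

Surfaces in JSJ decompositions have boundary. If $G$ is the pro-$p$ completion of the fundamental group of a compact surface, let $\Aut(G,\partial)$ be the group of automorphisms fixing the conjugacy class of each boundary element, and let $\Out(G,\partial)$ be its image in $\Out(G)$. For a pair of pants this is the norm one subgroup of Ihara's pro-$p$ braid group \cite{Ih}.

\begin{theorem}\label{boundary}
Let $G$ be the pro-$p$ completion of the fundamental group of a compact orientable surface with non-empty boundary and negative Euler characteristic. Then the conclusion of Theorem \ref{main} holds for $\Out(G,\partial)$.
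\end{theorem}

Following \cite{Ko}, we say that a pro-$p$ group $\Gamma$ has infinitely many ends if $H^1(\Gamma,\F_p[[\Gamma]])$ is infinite. The next theorem needs no assumption on the free factors.

\begin{theorem}\label{products}
Let $G\not\cong C_2\amalg C_2$ be a finitely generated pro-$p$ group which is a non-trivial free pro-$p$ product. Then $\Out(G)$ has an open pro-$p$ subgroup $\Gamma_0$ such that every open subgroup $\Gamma$ of $\Gamma_0$ has the following properties.
\begin{enumerate}
\item[(a)] $\Gamma$ has infinitely many ends, and its augmentation ideal has a free direct summand of infinite rank.
\item[(b)] If $\Gamma$ is torsion free, then $\Gamma\cong\Gamma'\amalg F_\omega$.
\end{enumerate}
If $G$ is virtually free, then $\Gamma_0$ can be chosen torsion free.
\end{theorem}

Part (b) of the next corollary complements the splittings of $\Aut(G)$ in \cite{Z}. Part (c) says that the commensurator rigidity theorems of Ivanov \cite{Iv} and Farb--Handel \cite{FH} fail in the pro-$p$ case.

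\begin{corollary}\label{consequences}
Let $G$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] $\Out(G)$ is not finitely generated.
\item[(b)] An open subgroup of $\Aut(G)$ is a non-fictitious amalgamated free pro-$p$ product over the group of inner automorphisms.
\item[(c)] The image of $\Out(G)$ in its abstract commensurator has infinite index.
\end{enumerate}
\end{corollary}

We do not identify the factor $\Gamma'$, and we do not decide whether torsion freeness is needed in Theorem \ref{products}(b).

\medskip
The paper is organized as follows. Section 2 fixes the setting.

In Section 3 we find a clopen set $X$ of conjugacy classes of $G$ on which an open subgroup $\Gamma$ of $\Out(G)$ acts freely. Thus $\F_p[[X]]$ is a free $\F_p[[\Gamma]]$-module.

In Section 4 we construct a cocycle $\tau:\Gamma\to\F_p[[X]]$. It is the Dennis trace (see \cite{Lo}) of the Whitehead torsion of an automorphism. Invariants of this kind are familiar in the graded and unipotent settings, from the traces of Morita \cite{Mo} and Enomoto--Satoh \cite{ES} and their relation to Jacobians and torsion \cite{MS,NSS}. Torsion was used to prove infinite generation in \cite{CFK}. What matters here is that $\tau$ takes values in measures on conjugacy classes, which can be restricted to $X$.

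In Section 5 we construct automorphisms which show that $\tau$ yields infinitely many homomorphisms $\Gamma\to\F_p$.

In Section 6 we turn such a cocycle into a free product decomposition. For finitely generated pro-$p$ groups, the relation between ends and free products was studied by Korenev \cite{Ko} and Wingberg \cite{Wi}. Our groups are infinitely generated, and we argue directly.

Section 7 completes the proofs.

\bigskip
{\bf Conventions.} All subgroups and modules are closed, and all maps and cocycles are continuous. We write $\Phi(G)$ for the Frattini subgroup, $d(G)$ for the minimal number of generators and $I_G$ for the augmentation ideal of $\F_p[[G]]$. For a profinite space $X$, the ring of continuous functions $X\to\F_p$ is $C(X)$, and $\F_p[[X]]$ is its dual. Iterated brackets are left-normed.

\section{Preliminaries}

\subsection{The three cases}

We treat the following cases together.
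\begin{enumerate}
\item[(I)] $G$ is as in Theorem \ref{products}.
\item[(II)] $G$ is a Demushkin group of rank at least $3$.
\item[(III)] $G$ is as in Theorem \ref{boundary}, and $\Sigma$ is the surface.
\end{enumerate}
A group of type (III) is free, so everything said about $G$ in case (I) applies to it.

In all cases, open subgroups of $G$ have trivial centralizer. We therefore identify $G$ with its group of inner automorphisms. For the same reason, restriction $\Aut(G)\to\Aut(U)$ is injective for every characteristic open subgroup $U$. The group $\Aut(G)$ is second countable and virtually pro-$p$ \cite[Sections 4.4, 4.5]{RZ}.

In case (I), fix a Grushko decomposition $G=G_1\amalg\dots\amalg G_s\amalg F(g_1,\dots,g_r)$, where the $G_i$ are non-trivial, freely indecomposable and not isomorphic to $\Z_p$. The $G_i$ are self-normalizing, and $\Aut(G)$ permutes their conjugacy classes \cite[Proposition 3.1]{WZ}. Let $T$ be the standard pro-$p$ tree of the graph of groups with a central vertex carrying the trivial group, one edge to each $G_i$, and $r$ loops. Thus
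$$V(T)=G\sqcup G/G_1\sqcup\dots\sqcup G/G_s ,$$
and $G$ acts freely on $E(T)$ with $s+r$ orbits.

For an open subgroup $W$ of $G$, let $\beta(W)$ be the first Betti number of the finite graph $W\backslash T$ in case (I). Put $\beta(W)=d(W)-1$ in case (II).

\begin{lemma}\label{beta}
\begin{enumerate}
\item[(a)] There is a characteristic open subgroup $U_0$ of $G$ such that $K=[U_0,U_0]$ has infinite index, and $\beta(W)\to\infty$ as the index of $W\leq U_0$ tends to infinity. In case (III) we may also assume that the genus of the cover of $\Sigma$ defined by $W$ tends to infinity.
\item[(b)] Let $W'\leq W$ be open subgroups with $|W:W'|=p$. The fixed space of $W/W'$ on $\Q_p\otimes W'^{\,ab}$ has codimension at least $(\beta(W')-3)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|W:W'|=p$, then
\begin{equation}\label{growth}
\beta(W')-1\geq p(\beta(W)-1).
\end{equation}
In case (I) this holds because $W/W'$ acts freely on the edges of $W'\backslash T$. In case (II) it is the multiplicativity of the Euler characteristic.

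In case (I), for normal $W$ we have
$$\beta(W)-1=|G:W|\Big(s+r-1-\sum_i|G_iW/W|^{-1}\Big),$$
which is positive for small $W$ since $G\not\cong C_2\amalg C_2$. So in all cases there is $U_0$ with $\beta(U_0)\geq2$, and its abelianization is infinite. In case (III), take $U_0$ so small that boundary elements have order at least $4$ modulo $U_0$. By the Riemann--Hurwitz formula its cover has genus at least $2$, and the genus of further covers grows with their degree. With \eqref{growth} this proves (a).

In case (I), $\Q_p\otimes W'^{\,ab}$ maps equivariantly onto $H_1(W'\backslash T,\Q_p)$, whose fixed space has dimension $\beta(W)$. In case (II), the dimension of $\Q_p\otimes W^{ab}$ is $\beta(W)$ or $\beta(W)+1$, and likewise for $W'$. Hence the codimension in (b) is at least $\beta(W')-\beta(W)-1$. Now use \eqref{growth}.
\end{proof}

We fix $U_0$ and $K$ for the rest of the paper.

\subsection{Filtrations}\label{filtrations}

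Let $U$ be a pro-$p$ group with a finite set of generators, each having a positive integer weight. Let $\mathfrak a_i\subseteq\F_p[[U]]$ be spanned by the products $(u_1-1)\cdots(u_j-1)$, where $u_1,\dots,u_j$ are generators of total weight at least $i$. Put $U_i=U\cap(1+\mathfrak a_i)$. Then $L=\bigoplus U_i/U_{i+1}$ is a restricted Lie algebra, and $A=\bigoplus\mathfrak a_i/\mathfrak a_{i+1}$ is its restricted enveloping algebra (\cite{Q}; see \cite{Er} for weights). In particular, $L$ is the set of primitive elements of the Hopf algebra $A$.

For $m\geq1$, let $\B_m$ consist of the $\alpha\in\Aut(U)$ with $(\alpha-1)\mathfrak a_i\subseteq\mathfrak a_{i+m}$ for all $i$. It suffices to check this on generators. So the $\B_m$ are open subgroups with trivial intersection, and they are normalized by the inner automorphisms. For $\alpha\in\B_m$, the map $\alpha-1$ induces a derivation of $A$ of degree $m$, which is zero exactly when $\alpha\in\B_{m+1}$. It sends the class of $u\in U_i$ to the class of $\alpha(u)u^{-1}\in U_{i+m}$, so it preserves $L$. Composition corresponds to addition of derivations, and conjugation by $u\in U_m$ gives $\ad\bar u$.

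The restricted Poincar\'e--Birkhoff--Witt theorem has the following standard consequence.

\begin{lemma}\label{PBW}
Let $\mathfrak s$ be a restricted subalgebra of $L$. Then $L\cap\mathfrak sA=\mathfrak s$, and every primitive element of the coalgebra $A/\mathfrak sA$ is the image of an element of $L$.
\end{lemma}

\subsection{Free actions}

If a profinite group $\Gamma$ acts freely on a profinite space $X$, then $X\cong\Gamma\times(\Gamma\backslash X)$ as a $\Gamma$-space \cite[Lemma 5.6.5]{RZ}. Thus $\F_p[[X]]$ is a free $\F_p[[\Gamma]]$-module. If $\Gamma$ is an infinite pro-$p$ group, this module has no non-zero fixed vector.

\section{A free action on conjugacy classes}

\subsection{A rigid Lie element}\label{Lie}

Let $R$ be the restricted enveloping algebra of a graded restricted Lie algebra generated in degree $2$. Let $r_1,\dots,r_n$, with $n\geq0$, be a basis of its degree $2$ part. Take letters $x_t$ for $t\in\Z/240$. The twelve letters with $t\equiv1\pmod{20}$ will be called \emph{special}, and we name them
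$$a_1,a_2,a_3,a_4,b,c,\qquad a_1',a_2',a_3',a_4',b',c'.$$
Choose $k\geq1$ and linearly independent Lie polynomials $y_1,\dots,y_n$, homogeneous of degree $k$ in the two elements $[a_1,a_2]$ and $[a_3,a_4]$. Define $y_i'$ in the same way from the primed letters. Give $x_t$ degree $3$ for odd $t$, and degree $3k+1$ for even $t$.

Let $A=R*\F_p\langle x_t\rangle$ be the free product of algebras, with the $x_t$ primitive. Let $L$ be its set of primitive elements. Put
$$w=\sum_t\,[x_t,x_{t+1},x_{t+3},x_{t+8}]+\Big[\sum_i[r_i,y_i],b,c\Big]+\Big[\sum_i[r_i,y_i'],b',c'\Big].$$
This element of $L$ is homogeneous of degree $\ell=6k+8$. Let $\langle w\rangle$ be the span of $w,w^p,w^{p^2},\dots$

\begin{proposition}\label{rigid}
\begin{enumerate}
\item[(a)] The centralizer of $w$ in $L$ is $\langle w\rangle$.
\item[(b)] Let $\delta$ be a derivation of $A$ of degree $m>\ell$ with $\delta(L)\subseteq L$ and $\delta(w)\in\langle w\rangle$. Then $\delta=\ad h$ for some $h\in\langle w\rangle$.
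\end{enumerate}
\end{proposition}

\begin{proof}
Extend the $r_i$ to a homogeneous basis of the augmentation ideal of $R$, and call its elements $R$-symbols. A \emph{symbol} is a letter or an $R$-symbol. The words in symbols with no two adjacent $R$-symbols form a basis of $A$. For a word $e$ in the letters, let $\partial_e$ be the linear map which deletes the suffix $e$ from a word, and kills the words without this suffix. We use the expansion
\begin{equation}\label{expansion}
[x,y,z,u]=xyzu-yxzu-zxyu+zyxu-uxyz+uyxz+uzxy-uzyx .
\end{equation}
Write $\partial_*$ for $\partial_e$ with $e=x_0x_1x_3x_8$. For homogeneous $h$ we have $\partial_*(hw)=h$. If $\deg h\geq\ell$, then also $\partial_*(wh)=w\,\partial_*h$. Finally, if $h\neq0$ and $x_t$ is not special, then $wh$ involves a word beginning with $x_t$.

\smallskip
(a) Let $0\neq h\in L$ be homogeneous with $hw=wh$. Then $h=\partial_*(wh)$. If $\deg h\geq\ell$, then $h\in L\cap wA=\langle w\rangle$ by Lemma \ref{PBW}. Otherwise $h$ is a multiple of $\partial_e(w)$ for a non-empty proper prefix $e$ of $x_0x_1x_3$ or for $e=x_0x_1x_3$. So $h$ involves only letters $x_t$ with $|t|\leq8$. Then $wh$ has a word beginning with $x_{100}$ and $hw$ has none, a contradiction.

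\smallskip
(b) First, $\delta(w)=0$. Indeed, $\delta(w)\in[L,L]$, so after killing the $r_i$ it lies in the ordinary free Lie algebra on the $x_t$. By the ordinary Poincar\'e--Birkhoff--Witt theorem, the image of $w^{p^j}$ does not lie there for $j\geq1$.

\smallskip\noindent{\bf Step 1.} \emph{For each $t$ there is $g\in A$ of degree $m$ such that}
\begin{equation}\label{pair}
\delta(x_j)\equiv gx_j \pmod{x_tA+x_{t+1}A}\qquad(j=t,\ t+1).
\end{equation}
Let $\Fol(i)$ consist of the letters $x_j$ with $j-i\in\{1,-1,-2,-3,-5,-7,-8\}$. If $x_i$ is special, add to it the other special letters and all $R$-symbols. Let $\mathfrak k$ be the span of the words that begin with an $R$-symbol, or with a letter $x_i$ followed by a symbol of $\Fol(i)$. It is a right ideal. Write each word of $w$ as $\pi\omega$, where $\pi$ consists of its first two symbols. By \eqref{expansion} and the choice of the $y_i$, every such $\pi$ lies in $\mathfrak k$.

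For a word $e$ of two letters we have
$$\partial_e\delta(\pi\omega)=\delta(\pi)\,\partial_e\omega+\pi\,\partial_e\delta(\omega)\equiv\delta(\pi)\,\partial_e\omega\pmod{\mathfrak k}.$$
By \eqref{expansion}, each of $x_{t+1}x_{t+8}$, $x_tx_{t+8}$, $x_{t+1}x_{t+3}$ and $x_tx_{t+3}$ is a suffix of exactly one word of $w$. Applying the four corresponding maps $\partial_e$ to $\delta(w)=0$, we get
\begin{equation}\label{prefix}
\delta(x_ix_j)\in\mathfrak k\qquad\text{for } i\in\{t+3,t+8\},\ j\in\{t,t+1\}.
\end{equation}
Let $-x_ig_i$ be the part of $\delta(x_i)$ beginning with $x_i$. The words beginning with $x_i$ in \eqref{prefix} show that every word of $\delta(x_j)-g_ix_j$ begins with a symbol of $\Fol(i)$. Since special letters are at distance at least $20$ from each other,
$$\Fol(t+3)\cap\Fol(t+8)=\{x_t,x_{t+1}\}.$$
Now take for $g$ the part of $g_{t+3}$ beginning outside $\Fol(t+3)$, plus the part of $g_{t+8}$ beginning inside $\Fol(t+3)$.

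\smallskip\noindent{\bf Step 2.} \emph{For each $j$ there is $h_j\in L$ of degree $m$ with $\delta(x_j)-[h_j,x_j]\in\F_p[x_j]$.}

Put $x=x_j$. By \eqref{pair} for $t=j$ and $t=j-1$, every word of $\delta(x)$ begins or ends with $x$. So $\delta(x)=hx$ in $M=A/xA$, for some $h\in M$ of degree $m$. Let $\eta=\Delta h-h\otimes1-1\otimes h$. Since $\delta(x)$ is primitive, $\eta\,(x\otimes1+1\otimes x)=0$. Right multiplication by $x$ is injective on the positive degree part of $M$. Looking at the highest degree in the first tensor factor, we get $\eta=0$. By Lemma \ref{PBW}, $h$ lifts to some $h_j\in L$, and then $\delta(x)-[h_j,x]\in L\cap xA\subseteq\F_p[x]$.

\smallskip\noindent{\bf Step 3.} \emph{There is $h\in L$ of degree $m$ with $\delta(x_j)=[h,x_j]$ for all $j$.}

By \eqref{pair}, $h_t\equiv g\equiv h_{t+1}$ modulo $x_tA+x_{t+1}A$. Lemma \ref{PBW} gives $h_t-h_{t+1}\in\F_p\langle x_t,x_{t+1}\rangle$. The sum of these differences over all $t$ is zero, so none of them has a word involving two different letters. It follows that $h_t-h_{t+1}=f_t-f_{t+1}$ with $f_t\in L\cap\F_p[x_t]$. Thus $h=h_t-f_t$ is independent of $t$, and
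$$\delta(x_j)=[h,x_j]+\lambda_jx_j^{n_j+1}$$
with $\lambda_j\in\F_p$ and $n_j\geq2$. Substituting in \eqref{prefix} gives $(h+\lambda_ix_i^{n_i})x_ix_{i-3}\in\mathfrak k$. A word with at least two symbols which is outside $\mathfrak k$ stays outside when letters are appended to it. Hence $h\equiv-\lambda_ix_i^{n_i}\pmod{\mathfrak k}$ for every $i$. The $x_i^{n_i}$ are distinct words outside $\mathfrak k$, so all $\lambda_i$ vanish.

\smallskip\noindent{\bf Step 4.} \emph{We have $h\in\langle w\rangle$.}

Put $u_i=\delta(r_i)-[h,r_i]\in L$, $v=\sum[u_i,y_i]$ and $v'=\sum[u_i,y_i']$. The equation $\delta(w)=0$ becomes
\begin{equation}\label{rest}
wh-hw=[v,b,c]+[v',b',c'].
\end{equation}
Applying $\partial_*$ gives $h\in wA+cbA+c'b'A$. By Lemma \ref{PBW}, $h$ lies in the subalgebra generated by $w,c,c'$. As $m>\ell$, we can write $h=wk_1+ck_2+c'k_3$ with $k_2,k_3\in wA+cA+c'A$. The sum $wA+cA+c'A+bA+b'A$ is direct, as one sees from first letters. Comparing the two expressions for $h$ gives $k_2\in bA$ and $k_3\in b'A$, and therefore $k_2=k_3=0$. So $h\in L\cap wA=\langle w\rangle$.

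\smallskip\noindent{\bf Step 5.} \emph{All $u_i$ vanish.}

The left side of \eqref{rest} is now zero. Applying $\partial_{bc}$ gives $v\in bA+cA+c'A$, so $v\in\F_p\langle b,c,c'\rangle$ by Lemma \ref{PBW}. Every word of $v$ involves some $a_j$, so $v=0$. By symmetry $v'=0$.

Let $B=\F_p\langle a_1,\dots,a_4\rangle$. As a $B$-bimodule, $A/B$ is free on the words whose first and last symbols are not among the $a_j$. Suppose that some $u_i$ is non-zero in $A/B$. In the equation $\sum(u_iy_i-y_iu_i)=0$, take the terms of highest degree in the right hand factor $B$. They contradict the linear independence of the $y_i$. Hence all $u_i$ lie in $B$. Similarly they lie in $\F_p\langle a_1',\dots,a_4'\rangle$, so they are zero. Thus $\delta=\ad h$.
\end{proof}

\subsection{Passing to the group}

\begin{proposition}\label{free action}
There are an open pro-$p$ subgroup $\A_0$ of $\Aut(G)$, containing $G$ and acting trivially on $G/\Phi(G)$, and an $\A_0$-invariant clopen subset $\Omega$ of $G$, with the following properties.
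\begin{enumerate}
\item[(a)] The stabilizer in $\A_0$ of each $g\in\Omega$ is $\langle g\rangle\cong\Z_p$.
\item[(b)] $\Omega\cap K$ contains infinitely many $\A_0$-orbits.
\item[(c)] If $G$ is free or Demushkin, then $\Omega\cap\Omega^{-1}=\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a characteristic open subgroup $U\leq U_0$ of $G$ with $\beta(U)>240$ and $\beta(U)>2d(U_0)+3$. We first filter $U$ so that its graded algebra is as in Subsection \ref{Lie}.

In case (I), the Kurosh theorem for open subgroups gives $U=U'\amalg F(x_t\mid t\in\Z/240)$. Give weight $2$ to a minimal set of generators of $U'$, and give the $x_t$ their degrees as weights. The graded algebra of $U$ is $R*\F_p\langle x_t\rangle$, where $R$ is that of $U'$.

In case (II), take $U$ inside the kernel of the orientation character modulo $p^3$. By Demushkin's theorem (see \cite{La1}),
\begin{equation}\label{Demushkin}
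U=\langle u_1,\dots,u_{2j}\mid u_1^q[u_1,u_2]\cdots[u_{2j-1},u_{2j}]\rangle,\qquad p^3\mid q,
\end{equation}
where $q=0$ is allowed. Let the $x_t$ be the last $240$ generators, and give weight $2$ to the others. The initial form of the relator is $\sum[r_{2i-1},r_{2i}]$. Its leading word $r_1r_2$ does not overlap itself, so it is a defining relation of the graded algebra (see \cite{Fo}). This algebra is again of the form $R*\F_p\langle x_t\rangle$.

Let $\Omega_1$ be the clopen set of elements of $U_\ell$ with initial form $w$. Let $\B$ be the open subgroup of $\Aut(G)$ whose elements restrict to elements of $\B_{\ell+1}$. For $g\in\Omega_1$ we have $\langle g\rangle\cong\Z_p$, and the initial forms of its elements span $\langle w\rangle$. Successive approximation with Proposition \ref{rigid}(a) gives $C_U(g)=\langle g\rangle$. Similarly,
\begin{equation}\label{stab}
\alpha\in\B \text{ and } \alpha(g)\in\langle g\rangle\quad\Longrightarrow\quad\alpha\in\langle g\rangle .
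\end{equation}
Indeed, if $\alpha|_U\in\B_m$, then Proposition \ref{rigid}(b) applies to its derivation. So multiplying $\alpha$ by an element of $\langle g\rangle\cap U_m$ moves its restriction into $\B_{m+1}$. Repeat this and pass to the limit.

Next we find $g_0\in\Omega_1\cap K$ with $C_G(g_0)=\langle g_0\rangle$. As $w$ is a sum of brackets, there is $g_1\in\Omega_1\cap[U,U]$. The image of $U_{\ell+1}\cap K$ spans a subspace of $\Q_p\otimes U^{ab}$ of codimension at most $d(U_0)$. By Lemma \ref{beta}(b), no non-trivial element of $G/U$ fixes this subspace pointwise. A lattice is not covered by finitely many proper subspaces. So there is $u\in U_{\ell+1}\cap K$ whose image has trivial stabilizer in $G/U$. For $g_0=g_1u$ we get $C_G(g_0)=C_U(g_0)=\langle g_0\rangle$.

Let $\N$ be a small open normal pro-$p$ subgroup of $\Aut(G)$, and let $\Omega_2\subseteq\Omega_1\cap g_0\B$ be a small clopen neighbourhood of $g_0$. Put $\A_0=\N G$ and $\Omega=\A_0(\Omega_2)$. As $\N$ and $\Omega_2$ shrink, the compact sets
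$$\{(\alpha,g)\in\A_0\times\Omega_2\mid\alpha(g)=g,\ \alpha\notin\langle g_0\rangle\B\}$$
have empty intersection. So we may assume that this set is empty. Since $\langle g_0\rangle\B=\langle g\rangle\B$ for $g\in\Omega_2$, (a) follows from \eqref{stab}.

By \eqref{stab}, the elements $g_0^\lambda\in\Omega_2\cap K$, with $\lambda\in\Z_p$ close to $1$, lie in distinct $\B$-orbits. As $\A_0\cap\B$ has finite index in $\A_0$, this gives (b).

If $G$ is free or Demushkin, then $g_0$ is not conjugate to $g_0^{-1}$. Otherwise $G$ would contain a non-abelian torsion free virtually procyclic pro-$p$ group, and there is no such group. So the compact sets $\{(\alpha,g)\in\A_0\times\Omega_2\mid\alpha(g)^{-1}\in\Omega_2\}$ also have empty intersection. This gives (c).
\end{proof}

From now on, $X$ is the profinite space of conjugacy classes of $G$ contained in $\Omega$. By (a), the group $\A_0/G$ acts freely on $X$. We regard elements of $C(X)$ as class functions on $G$ vanishing outside $\Omega$.

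\section{The torsion cocycle}

Put $\Lambda=\F_p[[G]]$.

\subsection{The Dennis trace}

A $1$-cocycle of $G$ with values in $C(\Omega)$ can be written as a function $\kappa:G\times\Omega\to\F_p$ with
$$\kappa(hh',g)=\kappa(h,h'gh'^{-1})+\kappa(h',g).$$

\begin{lemma}
Sending $\kappa$ to the function $g\mapsto\kappa(g,g)$ defines an isomorphism $H^1(G,C(\Omega))\to C(X)$.
\end{lemma}

\begin{proof}
The map is $C(X)$-linear, so it suffices to check it on the stalk at each point of $X$. Cohomology commutes with direct limits. Hence the stalk of the left side at the class of $g$ is $H^1(G,C(G/\langle g\rangle))=H^1(\langle g\rangle,\F_p)$, and the map on it is evaluation at $g$.
\end{proof}

Given $\varphi\in C(X)$, choose a corresponding $\kappa$ and extend it by zero to $G\times G$. Put $\psi(a,b)=\kappa(b,ab)$. This function factors through a finite quotient of $G$, so it extends bilinearly to $\Lambda\times\Lambda$. It satisfies
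\begin{equation}\label{Leibniz}
\psi(a,bc)=\psi(ca,b)+\psi(ab,c),\qquad\psi(1,a)=\varphi(a),\qquad\psi(a,1)=0 .
\end{equation}
For square matrices put $\psi(M,N)=\sum_{i,j}\psi(M_{ij},N_{ji})$. Then \eqref{Leibniz} still holds, with $\varphi(\tr a)$ in place of $\varphi(a)$. For $J\in GL_n(\Lambda)$ define
$$\Dt(J)(\varphi)=\psi(J^{-1},J).$$
Changing $\kappa$ by a coboundary adds $f(\tr JJ^{-1})-f(\tr J^{-1}J)=0$ to this, for some function $f$. So $\Dt(J)$ is a well defined element of $\F_p[[X]]$.

By \eqref{Leibniz}, $\Dt:GL_n(\Lambda)\to\F_p[[X]]$ is a homomorphism. It is continuous and $\A_0$-equivariant. On a block triangular matrix it is the sum of its values on the diagonal blocks. Reducing $\left(\begin{smallmatrix}1&M\\-N&1\end{smallmatrix}\right)$ to block diagonal form in two ways gives
\begin{equation}\label{MN}
\Dt(1+MN)=\Dt(1+NM)
\end{equation}
for rectangular matrices $M,N$ with $1+MN$ invertible.

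\subsection{The torsion of an automorphism}

We attach to $G$ a $\Lambda$-module $P$ with a semilinear action of $\A_0$.

In case (I), $\A_0$ preserves the conjugacy class of each $G_i$, since it acts trivially on $G/\Phi(G)$. We identify this class with $G/G_i$, so that $\A_0$ acts on $V(T)$. Let $P$ be the kernel of the augmentation $\F_p[[V(T)]]\to\F_p$. As $T$ is a pro-$p$ tree, $P\cong\F_p[[E(T)]]$ is free, with a basis $e_1,\dots,e_{s+r}$ of edges starting at the vertex $v_0=1\in G$. Write $\alpha(e_i)=\sum_jJ_{ij}e_j$ and put
$$\tau(\alpha)=\Dt(J).$$
If $G$ is free, then $P=I_G$ and $J$ is the Fox Jacobian of $\alpha$.

In case (II), let $P=I_G$, with minimal resolution $0\to\Lambda\xrightarrow{\partial}\Lambda^{d(G)}\to P\to0$. The action of $\alpha$ lifts to semilinear automorphisms of $\Lambda^{d(G)}$ and $\Lambda$, with matrices $J$ and $J'$. Put
$$\tau(\alpha)=\Dt(J)-\Dt(J').$$
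Two lifts differ by linear automorphisms of the form $1+\partial k$ and $1+k\partial$. So $\tau$ is well defined by \eqref{MN}. It is continuous, since it is continuous on the compact group of all lifts.

The matrix of a composite $\alpha\alpha'$ is $\alpha(J(\alpha'))J(\alpha)$. Hence in all cases $\tau:\A_0\to\F_p[[X]]$ is a cocycle:
$$\tau(\alpha\alpha')=\tau(\alpha)+\alpha\,\tau(\alpha').$$
In particular, if $\varphi\in C(X)$ is $\A_0$-invariant, then $\chi_\varphi(\alpha)=\tau(\alpha)(\varphi)$ defines a homomorphism $\A_0\to\F_p$.

\section{Automorphisms with non-zero torsion}

In this section $\A$ is an open subgroup of $\A_0$ containing $G$. In case (III) it is instead an open subgroup of $\A_0\cap\Aut(G,\partial)$ containing $G$.

\begin{proposition}\label{nonzero}
The homomorphisms $\chi_\varphi|_{\A}$, for $\A_0$-invariant $\varphi\in C(X)$, form an infinite dimensional space.
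\end{proposition}

The proof occupies the next three subsections.

\subsection{Reduction to a finite quotient}

By Proposition \ref{free action}(b), there are spaces $\mathcal V$ of invariant functions, of arbitrarily large finite dimension, whose non-zero elements do not vanish on $K$. Fix such a space, and a function $\psi$ for each $\varphi\in\mathcal V$. Choose a characteristic open subgroup $S_1\leq U_0\cap\Phi(G)$ so small that
\begin{itemize}
\item all these $\psi$ factor through $G/S_1$;
\item no element of $\Omega$ is central modulo $S_1$;
\item $\A$ contains every automorphism (in case (III), every element of $\Aut(G,\partial)$) that is trivial on $G/S_1$.
\end{itemize}
Let $S_2=KU_0^{p^k}$ with $k$ large. Put $S=S_1\cap S_2$ and $Q=G/S$. As $K$ has infinite index, we may assume $S_1\not\leq S_2$. So there is $z\in S_1$ whose image in $Q$ is central of order $p$. Put
$$\bar S=\langle z\rangle S_2,\qquad\nu=1+z+\dots+z^{p-1}\in\F_pQ .$$
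Then $\nu$ is central and $\nu^2=0$. As $k$ grows, the index of $\bar S$ in $G$ tends to infinity, whereas
\begin{equation}\label{bounded}
|\bar S:S|\leq p\,|G:S_1| .
\end{equation}

For $0\neq\varphi\in\mathcal V$, let $\varphi'$ be the product of $\varphi$ and the characteristic function $1_{S_2}$. It is invariant and non-zero, and it factors through $Q$. The map $\varphi\mapsto\chi_{\varphi'}$ is linear. So it suffices to find, for each such $\varphi$, an $\alpha\in\A$ with $\chi_{\varphi'}(\alpha)\neq0$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item[(a)] If $J\in GL_n(\Lambda)$ reduces to $1+\nu B$ over $\F_pQ$, then $\Dt(J)(\varphi')=\varphi'(\nu\tr B)$.
\item[(b)] Let $h\in\F_pQ$ have non-zero image in $\F_p[G/\bar S]$. Let $f\neq0$ be a function on $Q$ supported on $S_2/S$. Then $f(\nu gh)\neq0$ for some $g\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\varphi'$ we may use $\psi'(a,b)=\psi(a,b)1_{S_2}(ab)$. It factors through $Q$ and satisfies $\psi'(za,b)=\psi'(a,zb)$. Hence $\psi'(\nu B,\nu B)=\psi'(B,\nu^2B)=0$. By \eqref{Leibniz}, $\psi'(1-\nu B,1+\nu B)=\varphi'(\nu\tr B)$.

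(b) The image of $\nu h$ in $\F_p[G/S_2]$ is non-zero. So some left translate of $\nu h$ has a component in $\F_p[S_2/S]$ with non-zero augmentation. This component is a unit, so its left translates by $S_2/S$ span $\F_p[S_2/S]$.
\end{proof}

\subsection{Free products}

Assume case (I). For $u\in S$, let $[u]$ be the image of $(u-1)v_0\in P$ in $P_S=\bigoplus_i\F_pQ\,e_i$. This is the cycle that $u$ defines in the graph $S\backslash T$, and $u\mapsto[u]$ is a $G$-equivariant homomorphism. The corresponding map $\bar S\to H_1(\bar S\backslash T,\F_p)$ is onto, and its target has dimension $\beta(\bar S)$. By Lemma \ref{beta}(a) and \eqref{bounded}, it does not vanish on $S$ for large $k$. So there are $u\in S$ and $i$ such that the $i$-th coordinate $h$ of $[u]$ has non-zero image in $\F_p[G/\bar S]$.

By Lemma \ref{linear}(b), there is $g$ with $\varphi'(\nu gh)\neq0$. Let $u'$ be a product of conjugates of $u$ with $[u']=\nu g[u]$. Define an endomorphism $\alpha$ of $G$ as follows. If $e_i$ is the edge leading to a factor $G_j$, let $\alpha(x)=u'xu'^{-1}$ for $x\in G_j$. If $e_i$ corresponds to a free generator $g_j$, let $\alpha(g_j)=u'g_j$. On the other factors and free generators, $\alpha$ is the identity.

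Since $\alpha$ is trivial modulo $S\leq\Phi(G)$, it is an automorphism, and it lies in $\A$. On $P_S$ it sends $e_i$ to $e_i+\nu g[u]$ and fixes the other basis elements. By Lemma \ref{linear}(a), $\chi_{\varphi'}(\alpha)=\varphi'(\nu gh)\neq0$. This proves Proposition \ref{nonzero} in case (I).

\subsection{Demushkin groups and surfaces}

In case (II), put $\Pi=G$, $G'=1$ and $\rho=\mathrm{id}$. In case (III), let $\Pi$ be the pro-$p$ fundamental group of the double of $\Sigma$, based at a point of $\partial\Sigma$. Let $G$ and $G'$ be the groups of its two halves, and let $\rho:\Pi\to G$ be the folding retraction.

In both cases $\Pi$ is a pro-$p$ Poincar\'e duality group of dimension $2$, and $G'$ is a retract of it. Let $\Or$ be $\Z_p$ twisted by the character $\theta:\Pi\to1+p\Z_p$ for which $H_2(\Pi,\Or)\cong\Z_p$, and let $[\Pi]$ be a generator. In case (III), $\theta$ is trivial. Cap product with $[\Pi]$ is an isomorphism $H^1(\Pi,M)\to H_1(\Pi,M)$ for finite modules $M$ of exponent $p$.

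Below, $E$ is a quotient of $G$ through which $\theta$ factors, and homomorphisms $\Pi\to E$ are compatible with $\theta$. For commuting elements $a,b\in E$ in the kernel of $\theta$, let $a\wedge b\in H_2(E,\Or)$ be the class of the torus that they define.

\begin{lemma}\label{variation}
Let $M\leq\ker\theta$ be a finite elementary abelian normal subgroup of $E$ such that $m\wedge m'=0$ for all $m,m'\in M$. There is a homomorphism $\mu:H_1(E,M)\to H_2(E,\Or)$ with the following properties, in which the signs depend only on conventions.
\begin{enumerate}
\item[(a)] Given $f:\Pi\to E$ and a cocycle $c:\Pi\to M$, put $f_c(g)=c(g)f(g)$. Then
$$f_{c*}[\Pi]-f_*[\Pi]=\pm\mu f_*(c\cap[\Pi]).$$
\item[(b)] $\mu(a\otimes m)=\pm\,a\wedge m$ whenever $a\in\ker\theta$ commutes with $m\in M$.
\item[(c)] If $|M|=p$, then the image of $\mu$ is the kernel of $H_2(E,\Or)\to H_2(E/M,\Or)$.
\end{enumerate}
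\end{lemma}

\begin{proof}
Let $H$ be the kernel of the projection $H_2(M\rtimes E,\Or)\to H_2(E,\Or)$. The spectral sequence of this split extension gives an exact sequence
$$\textstyle\bigwedge^2M\to H\to H_1(E,M)\to0 .$$
The second map is induced by cap product with the tautological cocycle $M\rtimes E\to M$. Multiplication $M\rtimes E\to E$ induces a map $H\to H_2(E,\Or)$. By hypothesis it kills $\bigwedge^2M$, so it induces $\mu$.

For (a), use the element $(c,f)_*[\Pi]-(0,f)_*[\Pi]$ of $H$. For (b), use the torus defined by $a$ and $m$ in $M\rtimes E$. For (c), compare the spectral sequences of $M\times E\to E$ and $E\to E/M$ by means of multiplication. We have $H_2(M,\Z_p)=0$, and $H_1(E,M)\to H_1(E/M,M)$ is onto.
\end{proof}

The next lemma is a homological form of the successive approximation used to classify Demushkin groups \cite{La1}.

\begin{lemma}\label{lifting}
Let $N\leq\Phi(G)\cap\ker\theta$ be normal in $G$. Let $f:\Pi\to G/N$ agree with $\rho$ modulo $\Phi(G)$ and on $G'$. Suppose that $f_*[\Pi]=\rho_*[\Pi]$ in $H_2(G/N,\Or)$. Then $f$ lifts to a homomorphism $\Pi\to G$ which agrees with $\rho$ on $G'$.
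\end{lemma}

\begin{proof}
There is a chain of normal subgroups of $G$ descending from $N$ to $1$ with successive indices $p$. So it suffices to lift $f$, keeping all the hypotheses, to $E=G/N'$, where $M=N/N'$ has order $p$.

Let $\varepsilon\in H^2(G/N,M)$ be the class of the extension $E$. Since $\rho$ lifts to $E$, this class vanishes on $\rho_*[\Pi]=f_*[\Pi]$. So $f^*\varepsilon=0$, and $f$ has a lift $f_1$. On $G'$ it differs from $\rho$ by a homomorphism to $M$. This homomorphism extends to $\Pi$, as $G'$ is a retract. So we may assume that $f_1=\rho$ on $G'$.

By Lemma \ref{variation}(c), $f_{1*}[\Pi]-\rho_*[\Pi]$ lies in the image of $\mu$. As $f_1(G)=E$, it equals $\mu f_{1*}(a)$ for some $a\in H_1(\Pi,M)$ coming from $G$. The homomorphism $c:\Pi\to M$ dual to $a$ vanishes on $G'$, since cycles in different halves of a double have intersection number zero. By Lemma \ref{variation}(a), twisting $f_1$ by $c$ or $-c$ gives the required lift.
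\end{proof}

We now construct the automorphisms. Let $\langle\ ,\ \rangle$ be the intersection form on $H_1(\rho^{-1}S,\F_p)=H_1(\Pi,\F_pQ)$. It is skew-symmetric and $Q$-invariant. For $a\in S$, let $\xi_a:\Pi\to\F_pQ$ be a cocycle with $\xi_a\cap[\Pi]=a\otimes1$. For $b\in\rho^{-1}S$ we have
$$\xi_a(b)=\sum_{g\in Q}\langle ga,b\rangle\,g .$$
In case (III), $S$ and $G'\cap\rho^{-1}S$ are the groups of the two halves of the double of a cover of $\Sigma$, so they are orthogonal. By Shapiro's lemma, $\xi_a|_{G'}$ is a coboundary. We normalize $\xi_a$ to vanish on $G'$.

Take $a,b\in S\cap\ker\theta$. Put $N=\Phi(S)\cap\ker\theta$ and $E=G/N$. Then $M_0=(S\cap\ker\theta)/N$ is an $\F_pQ$-module, and we put $M=\nu M_0$. The pairing $\wedge$ on $M_0$ is bilinear, alternating and $Q$-invariant, so $\nu m\wedge m'=m\wedge\nu m'$. As $\nu^2=0$, Lemma \ref{variation} applies to $M$. Consider the cocycle
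$$c(g)=\xi_a(g)\,\nu b+\xi_b(g)\,\nu a .$$
We have
$$\pm\mu\rho_*(c\cap[\Pi])=a\wedge\nu b+b\wedge\nu a=a\wedge\nu b+\nu b\wedge a=0 .$$
By Lemmas \ref{variation}(a) and \ref{lifting}, the map $\rho_c:\Pi\to E$ lifts to a map $\Pi\to G$ which agrees with $\rho$ on $G'$. Let $\alpha$ be its restriction to $G$. It is trivial modulo $S$, so it is an automorphism. In case (III), each boundary element of $G$ is conjugate in $\Pi$ to its copy in $G'$, so $\alpha\in\Aut(G,\partial)$. Thus $\alpha\in\A$.

Let us compute $\chi_{\varphi'}(\alpha)$. Here $P=I_G$, and for $u\in S$ we write $[u]$ for the image of $u-1$ in $P_S$. Since $\alpha(g)\equiv c(g)g$ modulo $\Phi(S)$, the action of $\alpha$ on $P_S$ is
$$v\longmapsto v+\xi_a(v)\,\nu[b]+\xi_b(v)\,\nu[a],$$
where $\xi_a$ and $\xi_b$ are viewed as linear maps $P_S\to\F_pQ$. Lifting $[a]$ and $[b]$ to $(\F_pQ)^{d(G)}$, we may assume that $J$ reduces to $1+\nu B$, with $\tr B\equiv\xi_a(b)+\xi_b(a)$ modulo additive commutators.

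In case (II), this reduction of $J$ fixes the image of $\partial$ pointwise. So the reduction of $J'-1$ lies in the kernel of $\partial:\F_pQ\to(\F_pQ)^{d(G)}$. This kernel is the one-dimensional left ideal $H_2(S,\F_p)$, so it is spanned by $\sum_{g\in Q}g\in\nu\F_pQ$. The class function $\varphi'$ vanishes on the centre of $Q$, so $\sum_g\varphi'(g)=0$. By Lemma \ref{linear}(a), $\Dt(J')(\varphi')=0$.

Let $*$ be the involution induced by $g\mapsto g^{-1}$, both on $\F_pQ$ and on functions. Then $\xi_b(a)=-\xi_a(b)^*$. In both cases, Lemma \ref{linear}(a) gives
$$\chi_{\varphi'}(\alpha)=(\varphi'-\varphi'^*)\big(\nu\,\xi_a(b)\big).$$
The function $\varphi'-\varphi'^*$ is supported on $S_2/S$, and it is non-zero by Proposition \ref{free action}(c). Replacing $b$ by $gbg^{-1}$ replaces $\xi_a(b)$ by $g\,\xi_a(b)$. By Lemma \ref{linear}(b), it remains to choose $a$ and $b$ so that $\xi_a(b)$ has non-zero image in $\F_p[G/\bar S]$.

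By naturality of duality, the coefficient of $1$ in this image is the intersection number of $a$ and $b$ in $\rho^{-1}\bar S$. The rank of the intersection form on $H_1(\bar S,\F_p)$ is $d(\bar S)$ in case (II), and twice the genus of the cover in case (III). By Lemma \ref{beta}(a), it tends to infinity with $k$. On the other hand, $\theta(S)$ is generated by two elements. So by \eqref{bounded}, the image of $S\cap\ker\theta$ in $H_1(\bar S,\F_p)$ has bounded codimension. For large $k$ it is therefore not isotropic, and suitable $a,b$ exist. This finishes the proof of Proposition \ref{nonzero}. \qed

\subsection{Passing to outer automorphisms}

\begin{corollary}\label{outer}
Put $\Gamma=\A/G$. Then $\tau$ induces a cocycle $\Gamma\to\F_p[[X]]$, and the resulting homomorphism $\Gamma\to\F_p[[\Gamma\backslash X]]$ has infinite image.
\end{corollary}

\begin{proof}
By Proposition \ref{nonzero}, $\A$ is not finitely generated, so $\Gamma$ is infinite. As $G$ acts trivially on $X$, the restriction $\tau|_G$ is an $\A$-equivariant homomorphism. Its image is finite, so it is fixed by an open subgroup of $\Gamma$. This subgroup is infinite and acts freely on $X$. Hence $\tau|_G=0$, and $\tau$ factors through $\Gamma$. The second assertion follows from Proposition \ref{nonzero}.
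\end{proof}

\section{From cocycles to free products}

\begin{theorem}\label{criterion}
Let a pro-$p$ group $\Gamma$ act freely on a profinite space $X$, and let $\tau:\Gamma\to\F_p[[X]]$ be a cocycle. Put $Y=\Gamma\backslash X$, and let $V$ be the image of the induced homomorphism $\bar\tau:\Gamma\to\F_p[[Y]]$.
\begin{enumerate}
\item[(a)] The free module $\F_p[[\Gamma]]\widehat\otimes V$ is a direct summand of $I_\Gamma$. If $V$ is infinite, then so is $H^1(\Gamma,\F_p[[\Gamma]])$.
\item[(b)] If $\Gamma$ is torsion free, then $\Gamma\cong\Gamma'\amalg F$, where $F$ is free pro-$p$ and $F/\Phi(F)\cong V$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix an identification $X=\Gamma\times Y$ and a projection $\F_p[[Y]]\to V$.

(a) The cocycle gives a module homomorphism $I_\Gamma\to\F_p[[X]]\to\F_p[[\Gamma]]\widehat\otimes V$. It is onto by Nakayama's lemma, so it splits. Moreover, each functional $\lambda$ on $V$ gives a cocycle $\Gamma\to\F_p[[\Gamma]]$ whose image in $H^1(\Gamma,\F_p)$ is $\lambda\bar\tau$.

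(b) Let $H$ be the free pro-$p$ group on the space $X$. Let $\m=I_H$ and $H_k=H\cap(1+\m^k)$. Then $M_k=\m^k/\m^{k+1}=\F_p[[X^k]]$ is a free $\F_p[[\Gamma]]$-module. The group $L_k=H_k/H_{k+1}$ is the set of primitive elements of degree $k$ in the tensor algebra. This holds for finite $X$ by Subsection \ref{filtrations}, and in general by passing to the inverse limit. Thus $L_k\subseteq M_k$ is the common kernel of certain elements of $\F_p[\Sym(k)]$, namely the components of the coproduct.

\smallskip\noindent{\bf Step 1.} \emph{$L_k$ has a $\Gamma$-invariant complement $M_k'$ in $M_k$.}

The stabilizers of $\Gamma$ on $X^k/\Sym(k)$ are finite, hence trivial. So there is a $\Gamma$-equivariant symmetric map $X^k\to\Gamma$. If $Z$ is its fibre over $1$, then $X^k=\Gamma\times Z$, with $\Sym(k)$ acting only on $Z$. Hence $L_k=\F_p[[\Gamma]]\widehat\otimes L'$ for a subspace $L'$ of $\F_p[[Z]]$. Any complement of $L'$ gives $M_k'$.

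\smallskip\noindent{\bf Step 2.} \emph{The cocycle $\tau:\Gamma\to H/H_2$ lifts to a non-abelian cocycle $\Gamma\to H$.}

It suffices to lift a cocycle $c:\Gamma\to H/H_k$, with $k\geq2$, to $H/H_{k+1}$. The formula $\gamma*u=c(\gamma)\gamma(u)$ defines an action of $\Gamma$ on $\m/\m^{k+1}$, which induces the original action on each $M_j$. So the quotient $\m/\m^k$ is projective for this action. Choose an equivariant section $\sigma:\m/\m^k\to\m/\m^{k+1}$.

The identity $c(\gamma\gamma')=c(\gamma)\gamma(c(\gamma'))$ says that $c-1:\Gamma\to\m/\m^k$ is an additive cocycle for $*$. Hence so is $\sigma(c-1)$. Therefore $\tilde c=1+\sigma(c-1)$ is a multiplicative cocycle with values in the units of $\F_p[[H]]/\m^{k+1}$. Since $\tilde c$ lifts $c$, its values lie in the subgroup
$$(H/H_{k+1})(1+M_k)=(H/H_{k+1})\times(1+M_k').$$
The projection of $\tilde c$ to the first factor is the required lift.

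\smallskip\noindent{\bf Step 3.} \emph{The decomposition.}

By Step 2, we have a homomorphism
$$\Gamma\longrightarrow H\rtimes\Gamma=\Gamma\amalg F(Y)$$
which lifts $(\mathrm{id},\bar\tau):\Gamma\to\Gamma\times\F_p[[Y]]$. Let $F$ be free pro-$p$ with $F/\Phi(F)=V$. Choose a map $F(Y)\to F$ inducing the projection onto $V$. Choose also $j:F\to\Gamma$ such that $\bar\tau j$ is the natural map onto $V$. Let $N$ be the normal closure of $j(F)$, and put $\Gamma'=\Gamma/N$. The composite
$$f:\Gamma\longrightarrow\Gamma\amalg F(Y)\longrightarrow\Gamma'\amalg F$$
is an isomorphism on Frattini quotients. In particular it is onto.

The group $N/N^p[N,\Gamma]$ is a quotient of $V$, and $j$ embeds $V$ in $\Gamma/\Phi(\Gamma)$. So $N/N^p[N,\Gamma]$ embeds in $\Gamma/\Phi(\Gamma)$. By the five term exact sequence, inflation $H^2(\Gamma',\F_p)\to H^2(\Gamma,\F_p)$ is injective. Since $H^2(\Gamma'\amalg F,\F_p)=H^2(\Gamma',\F_p)$, the map $f^*$ is bijective in degree $1$ and injective in degree $2$. The five term sequence of $f$ gives $H^1(\ker f,\F_p)^\Gamma=0$. Hence $\ker f=1$.
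\end{proof}

\section{Proofs of the main results}

We need one more lemma, whose proof is a standard filtration argument.

\begin{lemma}\label{torsion free}
If $G$ is of type (II), or is of type (I) and virtually free, then $\Out(G)$ is virtually torsion free.
\end{lemma}

\begin{proof}
Choose a characteristic open subgroup $U$ which is non-abelian free, or is of the form \eqref{Demushkin} with $j\geq2$. Filter the free pro-$p$ group on its generators through the Magnus embedding into $\Z_p\langle\langle X_i\rangle\rangle$, giving weight $1$ to $p$ and weight $2$ to the $X_i$. By \cite{Laz}, the graded Lie algebra is free over $\F_p[\pi]$, where $\pi$ is induced by the $p$-th power map. By \cite{La2}, if the initial form of a single relator is not divisible by $\pi$, then it is a defining relation for the graded Lie algebra of the quotient.

Hence $\mathrm{gr}\,U=\F_p[\pi]\otimes\mathfrak l$, where the Lie algebra $\mathfrak l$ is free or has the single relation $\sum[X_{2i-1},X_{2i}]=0$. The centre of $\mathfrak l$ is trivial. In the second case one sees this in the enveloping algebra, using the basis of words avoiding $X_1X_2$: only scalars commute with both $X_3$ and $X_4$.

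Say that $\alpha\in\Aut(U)$ has depth at least $m$ if $\alpha(u)u^{-1}$ has weight at least $m+2$ for each generator $u$. The automorphisms of depth at least $2$ form an open pro-$p$ subgroup. Let $\alpha$ be a non-inner one, of maximal depth $m$ in its outer class. Then the derivation $\delta$ of $\mathrm{gr}\,U$ that it induces is not inner. Since $m\geq2$, the automorphism $\alpha^p$ has depth $m+1$ and induces $\pi\delta$. If $\alpha^p$ were inner, then $\pi\delta=\ad h$ for some $h$. This $h$ would be central modulo $\pi$, hence divisible by $\pi$, and $\delta$ would be inner. So $\alpha^p$ is not inner.

Now let $\N$ be an open pro-$p$ subgroup of $\Aut(G)$ with $\N\cap G\leq U$, whose elements have depth at least $2$ on $U$. If $\alpha\in\N$ and $\alpha^p\in G$, then $\alpha^p\in U$. So $\alpha|_U$ is inner, and $\alpha\in U$. Thus the image of $\N$ in $\Out(G)$ is torsion free.
\end{proof}

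\begin{proof}[Proof of Theorems \ref{main}, \ref{boundary} and \ref{products}]
Let $\Gamma_0=\A_0/G$ in cases (I) and (II), and let $\Gamma_0=(\A_0\cap\Aut(G,\partial))/G$ in case (III). If $G$ is virtually free or Demushkin, use Lemma \ref{torsion free} to replace $\Gamma_0$ by a torsion free open subgroup.

Let $\Gamma$ be open in $\Gamma_0$. It acts freely on $X$ by Proposition \ref{free action}. By Corollary \ref{outer}, Theorem \ref{criterion} applies with $V$ infinite. As $\Gamma$ is second countable, the free pro-$p$ group with Frattini quotient $V$ is $F_\omega$. All three theorems follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
Take a torsion free open subgroup $\Gamma=\Gamma'\amalg F_\omega$ of $\Out(G)$. Since $F_\omega\cong\Z_p\amalg F_\omega$, we may assume $\Gamma'\neq1$. Part (a) is clear. For (b), the preimage of $\Gamma$ in $\Aut(G)$ is the free pro-$p$ product of the preimages of $\Gamma'$ and $F_\omega$, amalgamated over $G$.

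For (c), every finite group acts on $\Gamma$ by fixing $\Gamma'$ and faithfully permuting part of a basis of $F_\omega$. A non-trivial permutation is non-trivial on every open subgroup. So the commensurator contains all finite groups. On the other hand, $\Gamma$ embeds in the commensurator, since its open subgroups have trivial centralizer. As $\Gamma$ is torsion free, it has infinite index there, and so does the image of $\Out(G)$.
\end{proof}

\end{document}
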